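\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\area}{\operatorname{area}}

\begin{document}
\title{Rational maps without non-atomic conformal measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a rational map need not have a non-atomic conformal measure
of any exponent. For each $h\in(1/2,1)$ we construct a rational map whose
Julia set is a Cantor set of dimension $h$, containing a parabolic fixed
point and a single critical point, which is not recurrent. A
$t$-conformal measure exists if and only if $t\ge h$. It is then unique,
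and it is a countable sum of Dirac measures on the inverse orbit of the
critical point. For every $d\ge3$ we obtain the same classification, with
$h=2$, for some polynomials of degree $d$ which have connected Julia sets
and no parabolic point.
\end{abstract}
\maketitle

\section{Introduction}
Much of the fractal geometry of a Julia set is studied through the
conformal measures introduced by Sullivan \cite{Su}. Every rational map
has one, and for a hyperbolic map it is the normalized Hausdorff measure.
When the Julia set contains a critical point, there may also be conformal
measures made of point masses on the inverse orbit of that point. For
ergodic theory one wants a conformal measure without atoms, and it is a
basic problem whether such a measure always exists. In this paper we
answer this problem in the negative. For each $h\in(1/2,1)$ we find a real
rational map
\[
 f(z)=\frac{z^{q+1}+z^q-v\e^q}{z^q-\e^q}
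\]
with a Julia set of dimension $h$ and no recurrent critical point, such
that all conformal measures of all exponents are carried by the inverse
orbit of the critical point $0$ (Theorem \ref{thm:A}). We also find
polynomials of every degree $d\ge3$ with connected Julia sets and no
non-atomic conformal measure (Theorem \ref{thm:B}).

Non-atomic conformal measures are known to exist for many classes of
maps. Aaronson-Denker-Urba\'nski \cite{ADU} obtained them for parabolic
maps, and McMullen \cite{Mc1} treated geometrically finite maps.
Graczyk-Smirnov \cite{GS} obtained them under a summability condition,
Przytycki and Rivera-Letelier \cite{PR} for topological Collet-Eckmann
maps, and Rivera-Letelier and Shen \cite{RS1} for backward contracting
maps which are expanding away from critical points. Avila-Lyubich
\cite{AL} found dissipative conformal measures of minimal exponent for
Feigenbaum maps. For unicritical polynomials with a priori bounds,
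Rivera-Letelier and Shen \cite{RS2} showed that the measure of minimal
exponent has no atom at the critical point. Graczyk-Smirnov
\cite[\S1.2]{GS} raised the question whether a conformal measure of
minimal exponent must be non-atomic when this exponent is the dimension of
the Julia set, and pointed to critical points with convergent Poincar\'e
series as a possible obstruction. For the existence problem it is not
enough to produce one atomic measure. We have to exclude every other
conformal measure, for every exponent.

The work of Urba\'nski \cite{U1}, \cite{U2}, surveyed in \cite{U3}, is
commonly quoted as giving a non-atomic conformal measure for all maps
without recurrent critical points in the Julia set, parabolic points being
allowed. Theorem \ref{thm:A} shows that in this generality the statement
needs an additional hypothesis. In our examples the dimension is less than
one, and a critical orbit accumulates at a parabolic point without landing
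on it. They do not affect the other cases.

Our argument runs as follows. First we describe the point masses of a
conformal measure along the inverse orbit of a critical point. The way we
split off this part of the measure and show that the rest vanishes is the
one used by Kajiwara-Watatani \cite{KW} to classify KMS states coming from
branched points of self-similar sets. Next we let the orbit of a critical
point of order $q$ make longer and longer excursions towards a parabolic
point. If it landed there, the dimension would exceed $q/(q+1)$ by
\cite{Mc1}. We choose the lengths of the excursions so that the
Poincar\'e series of the first return map near the critical point is
infinite for $t<h$ and less than one for $t=h$. The return map is then an
irregular system in the sense of Mauldin-Urba\'nski \cite{MU}. This is
analogous to the geometrically finite groups of convergent type which
Dal'bo-Otal-Peign\'e \cite{DOP} constructed in variable curvature. Last we
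treat polynomials in which one critical point is mapped to another, by a
category argument which uses a theorem of Shishikura \cite{Sh}.

The paper is arranged as follows. In section 2, we collect definitions and
known facts. In section 3, we study point masses and Poincar\'e series. In
section 4, we construct the parabolic maps and estimate their inverse
branches. In section 5, we classify the conformal measures for both
families.

All our examples have degree at least three. We do not know whether every
quadratic polynomial has a non-atomic conformal measure.

\section{Julia sets and conformal measures}
Let $f$ be a rational map of degree at least two and $J=J(f)$ its Julia
set. We refer to Milnor \cite{Mi} for basic facts. We denote by $P(f)$ the
union of the forward orbits of the critical values, omitting $\infty$ when
$f$ is a polynomial. We call $O(x)=\bigcup_{n\ge0}f^{-n}(x)$ the inverse
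orbit of $x$. We write $B(x,r)$ for an open Euclidean disc. We denote by
$|Df|$ the norm of the derivative in the spherical metric, except that for
polynomials we use the Euclidean metric.

\begin{defn}
Let $t>0$. A Borel probability measure $m$ on $J$ is called $t$-conformal
if
\begin{equation}\label{eq:conf}
 m(f(E))=\int_E|Df|^t\,dm
\end{equation}
for every Borel set $E$ on which $f$ is injective.
\end{defn}

A change of conformal metric multiplies $m$ by a positive continuous
density, so it does not change the set of atoms. Equation \eqref{eq:conf}
contains the equation for point masses
\begin{equation}\label{eq:mass}
 m(\{f(x)\})=|Df(x)|^t\,m(\{x\}),
\end{equation}
and for a purely atomic measure the two are equivalent. Images of null
sets are null. Since a non-empty open subset of $J$ is mapped onto $J$ by
some iterate, a conformal measure has full support.

A point $x\in J$ is called radial if there is $r>0$ such that arbitrarily
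small neighborhoods of $x$ are mapped homeomorphically by suitable
iterates $f^n$ onto the disc of radius $r$ about $f^n(x)$. The hyperbolic
dimension of $f$ is the supremum of the Hausdorff dimensions of the
compact forward invariant sets on which $f$ is expanding.

\begin{thm}[\cite{Su}, \cite{DU}, \cite{Pr}, \cite{Mc1}]\label{thm:delta}
There is a least exponent $\delta(f)$ for which a conformal measure
exists. It is equal to the hyperbolic dimension of $f$ and to the
Hausdorff dimension of the set of radial points.
\end{thm}

A polynomial is called Misiurewicz if each critical point in $\C$ is
preperiodic but not periodic. Then all its cycles in $\C$ are repelling,
and its filled Julia set is equal to $J$.

\begin{lemma}\label{lem:limit}
Let polynomials $f_j$ of degree $d$ converge to a Misiurewicz polynomial
$f$ of degree $d$. Let $m_j$ be $t_j$-conformal for $f_j$, where
$t_j\to t>0$. Then a subsequence of $(m_j)$ converges weakly to a
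$t$-conformal measure for $f$.
\end{lemma}
\begin{proof}
The sets $J(f_j)$ are uniformly bounded, so a subsequence converges to a
probability measure $m$. A compact set in the basin of $\infty$ for $f$
lies in that for $f_j$ when $j$ is large. Hence $m$ is supported on
$J(f)$. By \eqref{eq:mass} a conformal measure has no mass at critical
values. Therefore, for every continuous function $u$,
\[
 \int u\,|f_j'|^{t_j}\,dm_j=\int\sum_{f_j(x)=y}u(x)\,dm_j(y),
\]
where preimages are counted with multiplicity. The integrands converge
locally uniformly, so the same identity holds for $f$, $t$ and $m$. It
extends to bounded Borel functions $u$. Taking the characteristic function
of a critical point, we see that $m$ has no mass at critical values.
Taking that of $E$, we get \eqref{eq:conf}.
\end{proof}

\section{Point masses and Poincar\'e series}
For $x\notin P(f)$ we define the Poincar\'e series by
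\[
 G_t(x)=\sum_{n=0}^\infty\ \sum_{f^n(y)=x}|Df^n(y)|^{-t}.
\]
The following lemma is standard. Compare \cite[\S1.2]{GS} and
\cite[\S\S4--5]{KW}.

\begin{lemma}\label{lem:atom}
Let $c\in J\setminus P(f)$ be a critical point.
\begin{enumerate}
\item If $G_t(c)<\infty$, then
\[
 m_{c,t}=\frac1{G_t(c)}\sum_{n=0}^\infty\ \sum_{f^n(y)=c}
 |Df^n(y)|^{-t}\delta_y
\]
is $t$-conformal.
\item If $m$ is $t$-conformal and $m(O(c))>0$, then $G_t(c)<\infty$ and
the restriction of $m$ to $O(c)$ is a multiple of $m_{c,t}$.
\item If $m$ is $t$-conformal, then its restriction to $J\setminus O(c)$
satisfies \eqref{eq:conf}.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $c\notin P(f)$, the point $c$ is not periodic and it is the only
critical point in $O(c)$. The measure $m_{c,t}$ satisfies \eqref{eq:mass}
at $x\in O(c)\setminus\{c\}$ by the chain rule. At $x=c$ and at
$x\notin O(c)$ both sides vanish. This proves (1). If $f^n(y)=c$, then
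\eqref{eq:mass} gives $m(\{y\})=|Df^n(y)|^{-t}m(\{c\})$, and (2) follows.
We get (3) by subtraction.
\end{proof}

In the rest of this section $f$ is a polynomial of degree $d$, and
$g=\lim d^{-n}\log^+|f^n|$ is its Green function. We need the usual area
estimate in a uniform form.

\begin{lemma}\label{lem:area}
Assume that $B(x,2r)\cap P(f)=\emptyset$. Let $\eta>0$ and let
$W\subset B(x,r)$ be a disc on which $\eta<g<d\eta$. Then for
$y\in B(x,r)$ and $t\ge2$ we have
\[
 G_t(y)\le\left(K\,\frac{\area\{g<d\eta\}}{\area W}\right)^{t/2},
\]
where $K$ is an absolute constant.
\end{lemma}
\begin{proof}
All inverse branches $\phi$ of all iterates are univalent on $B(x,2r)$. By
the Koebe theorem, $|\phi'(y)|^2\area W\le K\area\phi(W)$. Since
$g\circ f=dg$, the sets $\phi(W)$ are mutually disjoint subsets of
$\{g<d\eta\}$. This proves the case $t=2$, and $G_t\le G_2^{t/2}$ for
$t\ge2$.
\end{proof}

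\begin{prop}\label{prop:mis}
Let $f$ be a Misiurewicz polynomial and $m$ a $t$-conformal measure with
$t\ge2$. Then $m$ is carried by the union of the sets $O(c)$, where $c$
runs over the critical points with $m(\{c\})>0$.
\end{prop}
\begin{proof}
The set $P(f)$ is finite. By Lemma \ref{lem:area}, each
$x\in J\setminus P(f)$ is the center of a disc $U$, disjoint from $P(f)$,
on which $G_t$ is bounded. Then
\[
 \sum_{n=0}^\infty m(f^{-n}(U))=\int_UG_t\,dm<\infty ,
\]
so almost every orbit visits $U$ only finitely often. Countably many such
discs cover $J\setminus P(f)$. Hence almost every orbit tends to $P(f)$.
Such an orbit converges to a repelling cycle, and so it lands on the
cycle. Thus $m$ is carried by a countable set of preperiodic points. By
\eqref{eq:mass}, a repelling periodic point is not an atom, and the image
of a non-critical atom is an atom. So the forward orbit of each atom
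contains a critical point which is an atom.
\end{proof}

\section{Contractions associated with a parabolic rational map}
We fix $h\in(1/2,1)$ and an integer $q\ge2$ with $h<q/(q+1)$. We put
\[
 s=1-\frac1q,\qquad \kappa=1-2h+sh=1-h\Bigl(1+\frac1q\Bigr)>0,\qquad
 \alpha=\frac{2h}{q\kappa}.
\]
For $\e>0$ and $v\in[-9/8,-7/8]$ we consider
\begin{equation}\label{eq:f}
 f(z)=\frac{z^{q+1}+z^q-v\e^q}{z^q-\e^q}
 =z+1+\frac{\e^q(z+1-v)}{z^q-\e^q}.
\end{equation}
The constants implied by $\lesssim$, $\gtrsim$, $\asymp$ and $O(\e)$
depend only on $h$ and $q$. We always assume that $\e$ is sufficiently
small in terms of $h$ and $q$.

The map $f$ has degree $q+1$, a parabolic fixed point at $\infty$, and $q$
simple poles on $|z|=\e$. It has a critical point of local degree $q$ at
$0$, with $f(0)=v$. For $|z|\ge1/4$ we have
\begin{equation}\label{eq:out}
 |f(z)-z-1|\lesssim\e,\qquad |f'(z)-1|\lesssim\e|z|^{-2}.
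\end{equation}
We put $H=\{\re z<1/2\}$ and $D=B(0,1/4)$. By \eqref{eq:out}, $f$ maps
$\C\setminus H$ into $\{\re z>1\}$. Hence $J\subset H\cup\{\infty\}$.

\begin{lemma}\label{lem:branch}
\begin{enumerate}
\item Each $y\in H$ has exactly one preimage $\tau(y)$ outside $D$. The
map $\tau:H\to H$ is univalent, $\tau(y)=y-1+O(\e)$, and
$(\tau^n)'=1+O(\e)$ on $H$ uniformly in $n$.
\item The map $f:D\cap f^{-1}(H)\to H$ is proper of degree $q$. If
$z\in D$ and $y=f(z)\in H$, then
\begin{gather*}
 |z|^q\asymp\e^q\frac{|y-v|}{|y-1|}\lesssim\e^q,\qquad
 |z^q-\e^q|\asymp\frac{\e^q}{|y-1|},\\
 |f'(z)|\asymp\e^{-1}|y-v|^s|y-1|^{2-s}.
\end{gather*}
\end{enumerate}
\end{lemma}
\begin{proof}
The equation $f(z)=y$ is equivalent to
\begin{equation}\label{eq:pre}
 z^q(z+1-y)=\e^q(v-y).
\end{equation}
For $y\in H$ and $|z|\le1/4$ we have $|y-v|\lesssim|y-1|$ and
$|z+1-y|\asymp|y-1|$. By Rouch\'e's theorem, \eqref{eq:pre} has $q$ roots
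in $D$, none on $\partial D$, and one simple root $\tau(y)$ outside. By
\eqref{eq:out} we have $\tau(y)=y-1+O(\e)$. So $\tau(H)\subset H$ and
$|\tau^j(y)|\gtrsim j$. Then
\[
 (\tau^n)'(y)=\prod_{j=1}^nf'(\tau^j(y))^{-1}
 =\prod_{j=1}^n\bigl(1+O(\e j^{-2})\bigr)=1+O(\e).
\]
The estimates in (2) follow from \eqref{eq:pre} and the identities
\[
 z^q-\e^q=\e^q\,\frac{v-1-z}{z+1-y},\qquad
 f'(z)=\frac{z^{q-1}\bigl(q(z+1-y)+z\bigr)}{z^q-\e^q}.\qedhere
\]
\end{proof}

It follows that the critical points other than $0$ are mapped into
$\C\setminus H$ and lie in the basin of $\infty$. We take a constant
$R\ge1$ such that $\Delta=\{|z|\le R\e\}$ contains $D\cap f^{-1}(H)$. Then
$J\cap D\subset\Delta$.

Let $x,x'\in D$ and $n>n'\ge0$. Since $H$ is convex, Lemma
\ref{lem:branch}~(1) gives
\[
 \tau^n(x)-\tau^{n'}(x')=(1+O(\e))\bigl(x-x'-(n-n')(1+O(\e))\bigr).
\]
As $|x-x'|<1/2$, we obtain
\begin{equation}\label{eq:tau}
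 |\tau^n(x)-\tau^{n'}(x')|\asymp|n-n'|\qquad(n\ne n').
\end{equation}
We also have $|\tau^n(x)-1|\asymp n+1$. We put $a=f(v)$. Then $a\in D$ and
$v=\tau(a)$. By \eqref{eq:tau}, $|\tau^n(x)-v|\asymp n+1$ for $n\ne1$.

Let $A=\{(n,j)\mid n\ge0,\ n\ne1,\ 1\le j\le q\}$. For $n\ne1$ the domain
$\tau^n(D)$ is simply connected and omits $v$. So there are $q$ univalent
maps $\varphi_{n,j}:D\to\Delta$ with $f\circ\varphi_{n,j}=\tau^n$. The
sets $\varphi_i(D)$, $i\in A$, are mutually disjoint. By Lemma
\ref{lem:branch} we have on $D$
\begin{equation}\label{eq:phi}
 |\varphi_{n,j}|\asymp\e,\qquad |\varphi_{n,j}'|\asymp\e(n+1)^{-2}.
\end{equation}
For a finite word $\omega=(i_1,\dots,i_k)$ in $A$ we put
$\varphi_\omega=\varphi_{i_1}\circ\cdots\circ\varphi_{i_k}$, which is the
identity for $k=0$, and $\|\varphi_\omega'\|=\sup_\Delta|\varphi_\omega'|$.
By the Koebe theorem, for $x,x'\in\Delta$,
\begin{equation}\label{eq:koebe}
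 |\varphi_\omega'(x)|\asymp\|\varphi_\omega'\|,\qquad
 |\varphi_\omega(x)-\varphi_\omega(x')|\asymp\|\varphi_\omega'\|\,|x-x'|.
\end{equation}

\begin{lemma}\label{lem:sep}
For distinct $(n,j),(n',j')\in A$ and $x,x'\in\Delta$ we have
\[
 |\varphi_{n,j}(x)-\varphi_{n',j'}(x')|\gtrsim
 \e\,\frac{1+|n-n'|}{(n+1)(n'+1)}.
\]
\end{lemma}
\begin{proof}
If $n=n'$, this follows from \eqref{eq:phi} and the Koebe $1/4$ theorem,
since the two images of $D$ are disjoint. Let $n\ne n'$. We write
$f(\e w)=S(w)/T(w)$ with $S=w^q(\e w+1)-v$ and $T=w^q-1$. For $|w|\le R$
we have $|S-T|\ge1$, so $|S'T-ST'|/(|S|^2+|T|^2)\lesssim1$. Thus $f$ is
Lipschitz with constant $O(1/\e)$ from $\Delta$ to the sphere with the
chordal metric. By \eqref{eq:tau}, the chordal distance between
$\tau^n(x)$ and $\tau^{n'}(x')$ is comparable to $|n-n'|/((n+1)(n'+1))$.
\end{proof}

For real $y<-3/2$, the equation \eqref{eq:pre} has a unique positive root
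$\sigma(y)$. It lies in $D$ and depends continuously on $(y,v)$. It
extends to a holomorphic inverse branch of $f$ on the half plane
$\{\re y<-3/2\}$. There Lemma \ref{lem:branch} gives
\begin{equation}\label{eq:sigma}
 |\sigma'(y)|\asymp\e|y|^{-2}.
\end{equation}
We number the branches so that $\varphi_{n,1}=\sigma\circ\tau^n$ for
$n\ge2$.

We now prescribe the lengths of the excursions of the critical orbit. We
put $p_0=1$, $n_1=2$, and for $k\ge1$
\[
 p_k=n_1\cdots n_k,\qquad n_{k+1}=\lceil p_k^{\alpha}\rceil,\qquad
 i_k=(n_k,1).
\]
Then $n_{k+1}\ge2$ and $p_k^\alpha\le n_{k+1}\le2p_k^\alpha$ for all
$k\ge0$. We put $\omega_k=(i_1,\dots,i_k)$.

\begin{lemma}\label{lem:param}
There are $v\in[-9/8,-7/8]$ and positive numbers $a_k\in\Delta$ such that
$a_0=a$ and $a_k=\varphi_{i_{k+1}}(a_{k+1})$ for all $k\ge0$.
\end{lemma}
\begin{proof}
By \eqref{eq:phi} the maps $\varphi_i$ contract distances in $D$ by a
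factor at most $1/2$. So the limits
\[
 a_k(v)=\lim_{l\to\infty}\varphi_{i_{k+1}}\circ\cdots\circ\varphi_{i_l}(0)
\]
exist uniformly in $v$. They are continuous in $v$ and satisfy the
recursion. They are positive, since $\tau$ is real on the real axis. The
real continuous function $f(v)-a_0(v)=v+1+O(\e)$ has opposite signs at the
end points of the interval, so it has a zero.
\end{proof}

From now on we fix such a $v$. The pole $\e$ belongs to $J$, so
$a=\lim\varphi_{\omega_k}(\e)\in J$, and hence $0\in J$. The forward orbit
of $v$ is
\[
 v,\ a_0,\ \tau^{n_1}(a_1),\dots,\tau(a_1),\ a_1,\ \tau^{n_2}(a_2),\dots,
\]
and it meets $D$ only at the points $a_k$. By \eqref{eq:phi} there is a
constant $c_0\in(0,1)$ with $|\varphi_i|\ge2c_0\e$ on $D$ for all
$i\in A$. We put $V=B(0,c_0\e)$. The orbit of $v$ does not meet $V$, so
the critical point $0$ is not recurrent.

If $z\in D$ and $f(z)\in\tau(\Delta)$, then $|f(z)-v|\lesssim\e$. Lemma
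\ref{lem:branch} gives $|z|\lesssim\e^{1+1/q}$. Therefore
\begin{equation}\label{eq:central}
 D\cap f^{-1}(\tau(\Delta))\subset V.
\end{equation}
For each finite word $\omega$, including the empty one, the domain
$\tau(\varphi_\omega(V))$ omits $v$, because the orbit of $v$ does not
meet $V$. So there are $q$ univalent maps $\psi_{\omega,j}:V\to V$ with
$f\circ\psi_{\omega,j}=\tau\circ\varphi_\omega$. We denote by $\Psi$ the
family of all these maps. They are inverse branches of the first return
map to $V$, and $\omega$ is determined by the visits to $D$ before the
return. Hence their images are mutually disjoint. By Lemma
\ref{lem:branch},
\begin{equation}\label{eq:psi}
 |\psi_{\omega,j}'(x)|\asymp
 \e\,\|\varphi_\omega'\|\,|\varphi_\omega(x)-a|^{-s}\qquad(x\in V).
\end{equation}

We put $\lambda_k=\|\varphi_{\omega_k}'\|$. By \eqref{eq:phi} there is a
constant $C$ such that
\begin{equation}\label{eq:lambda}
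 (\e/C)^kp_k^{-2}\le\lambda_k\le(C\e)^kp_k^{-2}.
\end{equation}

\begin{prop}\label{prop:upper}
For every $t\ge h$ we have
\[
 \sum_{i\in A}\|\varphi_i'\|^t\le\frac12,\qquad
 \sum_{\psi\in\Psi}\sup_V|\psi'|^t\le\frac12.
\]
\end{prop}
\begin{proof}
It is enough to treat $t=h$. Since $2h>1$, the first sum is $O(\e^h)$ by
\eqref{eq:phi}. This gives the first inequality, and it implies
$\sum_\omega\|\varphi_\omega'\|^h\le2$.

Every word $\omega$ is either some $\omega_k$, or is uniquely of the form
$\omega_k\,i\,\omega'$ with $k\ge0$ and $i\ne i_{k+1}$. We fix $k$ and put
$N=n_{k+1}$. Let $x\in V$, and recall that $a=\varphi_{\omega_k}(a_k)$.
Since $|x-a_k|\ge c_0\e$, \eqref{eq:koebe} and \eqref{eq:psi} give
\[
 |\psi_{\omega_k,j}'(x)|\lesssim\e\lambda_k(\e\lambda_k)^{-s}
 =(\e\lambda_k)^{1/q}.
\]
Let $\omega=\omega_k\,i\,\omega'$ with $i=(n,j')\ne i_{k+1}$. By
\eqref{eq:koebe} and Lemma \ref{lem:sep},
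\[
 |\varphi_\omega(x)-a|\asymp\lambda_k
 |\varphi_i(\varphi_{\omega'}(x))-\varphi_{i_{k+1}}(a_{k+1})|
 \gtrsim\e\lambda_k\frac{1+|n-N|}{(n+1)N}.
\]
Therefore
\[
 |\psi_{\omega,j}'(x)|\lesssim\e\,(\e\lambda_k)^{1/q}\,
 \|\varphi_{\omega'}'\|\,(n+1)^{-2}
 \left(\frac{(n+1)N}{1+|n-N|}\right)^s.
\]
We claim that
\[
 \sum_{n=0}^\infty(n+1)^{-2h}
 \left(\frac{(n+1)N}{1+|n-N|}\right)^{sh}\lesssim N^\kappa.
\]
Indeed, up to constants, the parts $n\le N/2$, $N/2<n\le2N$ and $n>2N$ are
bounded respectively by
\[
 \sum_{n\le N/2}(n+1)^{\kappa-1},\qquad
 N^{2sh-2h}\sum_{l=1}^{N+1}l^{-sh},\qquad
 N^{sh}\sum_{n>2N}n^{-2h}.
\]
Each of them is $O(N^\kappa)$, because $\kappa>0$, $sh<1$ and $2h>1$.

We sum over $j$, $\omega'$, $i$ and $k$. Using \eqref{eq:lambda},
$n_{k+1}\le2p_k^\alpha$ and $\alpha\kappa=2h/q$, we get
\[
 \sum_{\psi\in\Psi}\sup_V|\psi'|^h
 \lesssim\sum_{k=0}^\infty(\e\lambda_k)^{h/q}n_{k+1}^\kappa
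 \lesssim\e^{h/q}\sum_{k=0}^\infty(C\e)^{kh/q}\lesssim\e^{h/q}.
\]
This is at most $1/2$ for small $\e$.
\end{proof}

From now on $\e$ is also fixed. Since $p_{k+1}\ge p_k^{1+\alpha}$, we have
$k=o(\log p_k)$. Hence, as $k\to\infty$,
\begin{equation}\label{eq:asymp}
 \lambda_k=p_k^{-2+o(1)},\qquad n_{k+1}=p_k^{\alpha+o(1)}.
\end{equation}

\begin{prop}\label{prop:lower}
If $0<t<h$, then $\sum_{\psi\in\Psi}\inf_V|\psi'|^t=\infty$.
\end{prop}
\begin{proof}
We put $N=n_{k+1}$ and consider the $N$ words $\omega=\omega_k\,(n,1)$
with $N<n\le2N$. For $x\in V$, the segment joining $\tau^n(x)$ and
$\tau^N(a_{k+1})$ has length $O(N)$. It lies in the domain of $\sigma$ and
in $\{\re y\le-N/2\}$. By \eqref{eq:sigma} we have
$|\varphi_{n,1}(x)-a_k|\lesssim\e/N$. Then \eqref{eq:koebe} and
\eqref{eq:psi} give
\[
 |\psi_{\omega,1}'(x)|\gtrsim\e^2\lambda_kN^{-2}(\e\lambda_k/N)^{-s}
 =\e(\e\lambda_k)^{1/q}N^{-1-1/q}.
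\]
By \eqref{eq:asymp} these words contribute at least
$p_k^{\theta(t)+o(1)}$ to the sum, where
\[
 \theta(t)=\alpha\Bigl(1-t\Bigl(1+\frac1q\Bigr)\Bigr)-\frac{2t}q .
\]
The function $\theta$ is strictly decreasing and $\theta(h)=0$. So
$\theta(t)>0$, and we let $k\to\infty$.
\end{proof}

\begin{prop}\label{prop:pole}
There are $z_k\in V$ and $l_k\ge1$ such that $f^{l_k}(z_k)$ is the pole
$\e$ and $(f^{l_k})'(z_k)\to0$.
\end{prop}
\begin{proof}
Since $f(a_k)=\tau^{n_{k+1}}(a_{k+1})$, Lemma \ref{lem:branch} gives
$|a_k^q-\e^q|\asymp\e^q/n_{k+1}$. As $a_k>0$, we have
$|a_k-\e|\lesssim\e/n_{k+1}$. We take $z_k\in D$ with
$f(z_k)=\tau(\varphi_{\omega_k}(\e))$. Then $z_k\in V$ by
\eqref{eq:central}, and some iterate $f^{l_k}$ maps $z_k$ to $\e$. By
Lemma \ref{lem:branch}, \eqref{eq:koebe} and \eqref{eq:asymp},
\[
 |(f^{l_k})'(z_k)|\asymp\frac{(\lambda_k|a_k-\e|)^s}{\e\lambda_k}
 \lesssim(\e\lambda_k)^{-1/q}n_{k+1}^{-s}=p_k^{2/q-\alpha s+o(1)}.
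\]
This tends to zero, because $\alpha s-2/q=2(2h-1)/(q\kappa)>0$.
\end{proof}

\section{Classification of conformal measures for two families}

\subsection{Maps without recurrent critical points}
Let $f$ be the map constructed in section 4. We denote the limit sets of
the two systems of contractions by
\[
 \Lambda=\bigcap_{k\ge1}\ \bigcup_{\omega\in A^k}\varphi_\omega(\Delta),
 \qquad
 \Lambda'=\bigcap_{k\ge1}\ \bigcup_{\psi_1,\dots,\psi_k\in\Psi}
 \psi_1\circ\cdots\circ\psi_k(V).
\]

\begin{lemma}\label{lem:orbit}
Every point of $J$ is mapped into $\{0,\infty\}\cup\Lambda\cup\Lambda'$ by
some iterate of $f$. Every point of $O(0)$ has the form
\begin{equation}\label{eq:form}
 \tau^n\circ\varphi_\omega\circ\psi_1\circ\cdots\circ\psi_k(0)
\end{equation}
with $n,k\ge0$, a finite word $\omega$, and $\psi_1,\dots,\psi_k\in\Psi$.
\end{lemma}
\begin{proof}
Outside $D$ the map $f$ increases the real part by at least $1/2$. Since
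$J\subset H\cup\{\infty\}$, the orbit of each point of $J\cap\C$ enters
$D$. So this point is $\tau^n(x)$, where $x\in J\cap D$ is the point of
first entry.

Let $z\in J\cap D$ be different from the poles. We write
$f(z)=\tau^n(x)$, so that $x$ is the next visit to $D$. If $n\ne1$, then
$z=\varphi_{n,j}(x)$ for some $j$, and $z\notin V$. If $n=1$, then
$z\in V$ by \eqref{eq:central}. Consequently, if $z$ and $z'$ are
successive visits of an orbit in $J$ to $V$, then $z=\psi(z')$ for some
$\psi\in\Psi$. Applying this to an orbit which ends at $0\in V$, we get
\eqref{eq:form}. An orbit in $J$ which does not reach $\infty$ visits $D$
infinitely often. It meets $\Lambda'$ if it visits $V$ infinitely often,
and it meets $\Lambda$ otherwise.
\end{proof}

\begin{lemma}\label{lem:finite}
We have $G_t(0)<\infty$ for $t\ge h$.
\end{lemma}
\begin{proof}
The norm at $0$ of the derivative of the inverse branch in
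\eqref{eq:form}, in the spherical metric, is at most a constant times
\[
 (n+1)^{-2}\,\|\varphi_\omega'\|\prod_{l=1}^k\sup_V|\psi_l'|.
\]
The $t$-th powers of these numbers have a finite sum, by Proposition
\ref{prop:upper} and $2t>1$.
\end{proof}

\begin{thm}\label{thm:A}
Let $1/2<h<1$, and let $q\ge2$ be an integer with $h<q/(q+1)$. For every
sufficiently small $\e>0$ there is a real number $v$ such that the
rational map \eqref{eq:f} of degree $q+1$ has the following properties.
\begin{enumerate}
\item The only critical point in $J$ is $0$, and it is not recurrent. The
other critical points lie in the basin of the parabolic point $\infty$.
\item A $t$-conformal measure exists if and only if $t\ge h$.
\item For each $t\ge h$, the purely atomic measure $m_{0,t}$ is the unique
$t$-conformal measure.
\item $J$ is a Cantor set. Its Hausdorff dimension and the hyperbolic
dimension of $f$ are equal to $h$.
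\end{enumerate}
In particular, $f$ has no non-atomic conformal measure.
\end{thm}
\begin{proof}
We proved (1) in section 4. It shows that $0\notin P(f)$. By Lemma
\ref{lem:finite} and Lemma \ref{lem:atom}, $m_{0,t}$ is $t$-conformal for
$t\ge h$.

Conversely, let $m$ be $t$-conformal. We put $d\mu=(1+|z|^2)^t\,dm$ on
$\C$. Then $\mu(f(E))=\int_E|f'|^t\,d\mu$ if $E\subset\C$ contains no pole
and $f$ is injective on $E$. Since $0\in J$, we have $0<\mu(V)<\infty$.
The sets $\psi(V)\subset V$ are mutually disjoint, so
\[
 \mu(V)\ge\sum_{\psi\in\Psi}\int_V|\psi'|^t\,d\mu
 \ge\mu(V)\sum_{\psi\in\Psi}\inf_V|\psi'|^t.
\]
Proposition \ref{prop:lower} shows that $t\ge h$. This proves (2).

By Proposition \ref{prop:upper} we have $\mu(\Lambda)\le2^{-k}\mu(\Delta)$
and $\mu(\Lambda')\le2^{-k}\mu(V)$ for all $k$. So both sets are null. By
Proposition \ref{prop:pole},
\[
 \mu(\{\e\})=|(f^{l_k})'(z_k)|^t\mu(\{z_k\})
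 \le|(f^{l_k})'(z_k)|^t\mu(V)\longrightarrow0.
\]
Hence $m(\{\e\})=0$, and $m(\{\infty\})=0$ by \eqref{eq:mass}. Since $0$
is the only critical point in $J$, the set $f^{-n}(E)\setminus O(0)$ is
null whenever $E$ is null. By Lemma \ref{lem:orbit}, $m$ is carried by
$O(0)$. Lemma \ref{lem:atom} gives $m=m_{0,t}$, and (3) is proved.

For the $k$-th covers in the definitions of $\Lambda$ and $\Lambda'$, the
sum of the $h$-th powers of the diameters is at most $2^{-k}$ by
Proposition \ref{prop:upper}. So both sets have $h$-dimensional Hausdorff
measure zero, and so has $J$ by Lemma \ref{lem:orbit}. On the other hand,
the hyperbolic dimension is $h$ by (2) and Theorem \ref{thm:delta}. Thus
$J$ has dimension $h$. It is perfect, and it is totally disconnected since
$h<1$.
\end{proof}

\begin{rem}
For $1/2<h<2/3$ we can take $q=2$, and then $f$ is cubic. If the Hausdorff
or packing measure of $J$ in some dimension were positive and finite, its
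normalized restriction to $J$ would be a non-atomic conformal measure. So
this does not happen for the maps in Theorem \ref{thm:A}.
\end{rem}

\subsection{Polynomials with connected Julia sets}
We fix $d\ge3$. For $b\in\C\setminus\{0\}$ we put
\[
 Q(z)=(1-z)^{d-1}(1+(d-1)z),\qquad f_b=bQ.
\]
Since $Q'(z)=-d(d-1)z(1-z)^{d-2}$, the critical points of $f_b$ in $\C$
are $0$ and $1$. We have $f_b(1)=0$ and $f_b(0)=b$.

Let $M$ be the Mandelbrot set. We use the following known results.
\begin{enumerate}
\item[(a)] (Douady-Hubbard \cite[Chapter IV]{DH}) Consider an analytic
family of quadratic-like maps over a disc. Suppose that for parameters
near the boundary the critical value lies outside the domain of the map
and winds once around the critical point. Then the parameters with
connected Julia set form a compact set $M'$, and there is a homeomorphism
$\chi:M'\to M$ such that the map with parameter $b$ is quasiconformally
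conjugate to $z^2+\chi(b)$ near the filled Julia sets.
\item[(b)] (Shishikura \cite[proof of Theorem B]{Sh}) For $c$ in a
residual subset of $\partial M$, the hyperbolic dimension of $z^2+c$ is
$2$.
\item[(c)] (Gehring-V\"ais\"al\"a \cite{GV}) A quasiconformal map between
plane domains takes sets of Hausdorff dimension $2$ to sets of Hausdorff
dimension $2$.
\end{enumerate}
We also recall that the Misiurewicz parameters form a dense subset of
$\partial M$. The next lemma is proved by the rescaling argument of
\cite{DH} and McMullen \cite{Mc2}. We give the proof because we must keep
the second critical point away from the postcritical set.

\begin{lemma}\label{lem:copy}
There are a compact set $M'\subset\C\setminus\{0\}$, a homeomorphism
$\chi:M'\to M$, an integer $N$ and $r>0$ with the following properties.
For $b\in M'$, $f_b^N$ has a quadratic-like restriction with critical
point $0$, which is quasiconformally conjugate to $z^2+\chi(b)$ near its
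filled Julia set $K_b$. The set $\hat K_b=\bigcup_{j=0}^{N-1}f_b^j(K_b)$
contains $P(f_b)$ and does not meet $B(1,2r)$.
\end{lemma}
\begin{proof}
The polynomial $Q-1$ has a zero of order exactly two at $0$, so it has
another zero $b_0$. Then $b_0$ is a non-critical fixed point of $f_{b_0}$.
Hence $f_{b_0}$ is Misiurewicz and $b_0$ is repelling. For $b$ near $b_0$,
let $\beta(b)$ be the continuation of this fixed point and $\rho(b)$ its
multiplier, and put $\rho_0=\rho(b_0)$. Let $L_b$ be the entire function
with
\[
 L_b(0)=\beta(b),\qquad L_b'(0)=1,\qquad f_b(L_b(w))=L_b(\rho(b)w).
\]
It is holomorphic in $b$. For $(b,z)$ near $(b_0,0)$ we can write
\[
 f_b(z)=L_b\bigl(\gamma(b)+z^2\phi(b,z)\bigr),
\]
where $\gamma(b_0)=0$ and $\phi(b_0,0)\ne0$. Moreover
$\gamma'(b_0)=1-\beta'(b_0)=1-(1-\rho_0)^{-1}\ne0$.

The point $-1/(d-1)$ lies in $J(f_{b_0})$ and not in
$P(f_{b_0})=\{0,b_0\}$. By the functional equation, $L_{b_0}$ takes this
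value at a point where $L_{b_0}'\ne0$. Since $-1/(d-1)$ is a simple zero
of $f_{b_0}$, the function $L_{b_0}$ has a simple zero. We continue it to
a zero $w(b)$ of $L_b$, and put $F_n(b)=\rho(b)^n\gamma(b)-w(b)$. Then
\[
 F_n(b_0+\rho_0^{-n}u)\longrightarrow\gamma'(b_0)u-w(b_0)
\]
locally uniformly in $u\in\C$. So $F_n$ has a zero $b_n$ with
$\rho_0^n(b_n-b_0)$ bounded, and
$\rho_0^nF_n(b_n+\rho_0^{-2n}\xi)\to\gamma'(b_0)\xi$. We have
\[
 f_b^{n+1}(z)=L_b\bigl(w(b)+F_n(b)+\rho(b)^nz^2\phi(b,z)\bigr).
\]
Hence, with $b=b_n+\rho_0^{-2n}\xi$,
\[
 \rho_0^nf_b^{n+1}(\rho_0^{-n}\zeta)\longrightarrow
 L_{b_0}'(w(b_0))\bigl(\gamma'(b_0)\xi+\phi(b_0,0)\zeta^2\bigr)
\]
locally uniformly in $(\xi,\zeta)\in\C^2$. After a linear conjugation in
$\zeta$ and a linear change of $\xi$, the limit is $\zeta^2+\xi$.

We fix a large $n$, put $N=n+1$, and denote the rescaled map by $T_\xi$.
For $|\xi|<5$ we put
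$U_\xi=\{\zeta\mid|\zeta|<5,\ |T_\xi(\zeta)|<10\}$. Then
$U_\xi\subset B(0,4)$, and $T_\xi:U_\xi\to B(0,10)$ is an analytic family
of quadratic-like maps with critical point $0$. The critical value is
close to $\xi$, so (a) gives $M'$ and $\chi$.

The set $\hat K_b$ is forward invariant and contains $0$, so it contains
$P(f_b)$. Suppose that $f_b^j(z)=1$ with $z\in K_b$ and $0\le j<N$. Then
$z$ is a critical point of $f_b^N$, so $z=0$ and $j\ge1$. But then
$(f_b^N)'$ has a multiple zero at $0$, which is impossible for a
quadratic-like map. Thus $1\notin\hat K_b$. Since
$\{(b,z)\mid b\in M',\ z\in\hat K_b\}$ is compact, the number $r$ exists.
\end{proof}

We put $Z=\chi^{-1}(\partial M)$. Let $Z_0$ be the dense set of $b\in Z$
for which $\chi(b)$ is a Misiurewicz parameter. For $b\in Z_0$ the point
$0$ is preperiodic and not periodic under $f_b$, so $f_b$ is Misiurewicz.

\begin{lemma}\label{lem:uniform}
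There are a non-empty open subset $Y$ of $Z$ and $C_1>0$ such that
$G_t(1)\le C_1^t$ for $f_b$ whenever $b\in Y$ and $t\ge2$. If
$b\in Y\cap Z_0$ and $t\ge2$, every $t$-conformal measure $m$ for $f_b$
satisfies $m(\{1\})\ge C_1^{-t}$.
\end{lemma}
\begin{proof}
We take $b_*\in Z_0$. Since $1\in J(f_{b_*})$, there are $\eta>0$ and a
closed disc $W\subset B(1,r)$ on which the Green function of $f_{b_*}$
satisfies $\eta<g<d\eta$. For $b$ near $b_*$ these inequalities persist,
and the sets $\{g<d\eta\}$ are uniformly bounded. The first assertion
follows from Lemma \ref{lem:area} and Lemma \ref{lem:copy}.

The point $0$ is a critical value, so $m(\{0\})=0$ by \eqref{eq:mass}. For
$b\in Y\cap Z_0$, Proposition \ref{prop:mis} shows that $m$ is carried by
the inverse orbit of $1$. Then $m=m_{1,t}$ by Lemma \ref{lem:atom}, and
$m(\{1\})=1/G_t(1)$.
\end{proof}

\begin{prop}\label{prop:generic}
For $b$ in a residual subset of $Y$, every conformal measure for $f_b$ of
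exponent at least $2$ has an atom at $1$.
\end{prop}
\begin{proof}
For an integer $k\ge2$, let $Y_k$ be the set of $b\in Y$ such that
\[
 m(B(1,1/k))>\tfrac12C_1^{-t}
\]
for all $t\in[2,k]$ and all $t$-conformal measures $m$ for $f_b$. We claim
that each $b\in Y\cap Z_0$ is an interior point of $Y_k$. Otherwise there
are parameters tending to $b$, exponents $t_j\to t\in[2,k]$, and
$t_j$-conformal measures which violate the inequality. By Lemma
\ref{lem:limit}, a subsequence converges to a $t$-conformal measure $m$
for $f_b$. As $B(1,1/k)$ is open, $m(B(1,1/k))\le\frac12C_1^{-t}$. This
contradicts Lemma \ref{lem:uniform}.

Thus $\bigcap_kY_k$ is residual in $Y$. For $b$ in this set and $t\ge2$,
we let $k\to\infty$ and get $m(\{1\})\ge\frac12C_1^{-t}$.
\end{proof}

\begin{thm}\label{thm:B}
Let $d\ge3$. For uncountably many $b$, the polynomial
\[
 f_b(z)=b(1-z)^{d-1}(1+(d-1)z)
\]
has the following properties.
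\begin{enumerate}
\item The Julia set is connected and has Hausdorff dimension $2$. All
periodic points in it are repelling.
\item A $t$-conformal measure exists if and only if $t\ge2$.
\item For each $t\ge2$, the purely atomic measure $m_{1,t}$ is the unique
$t$-conformal measure.
\end{enumerate}
In particular, $f_b$ has no non-atomic conformal measure.
\end{thm}
\begin{proof}
For each $n$, the parameters $c\in\partial M$ for which the $n$-th iterate
of $z^2+c$ has an indifferent fixed point form a closed set. It contains
no Misiurewicz parameter, so it is nowhere dense. Using also (b), we find
a residual set of $b\in Y$ for which Proposition \ref{prop:generic}
applies, all cycles of $z^2+\chi(b)$ in $\C$ are repelling, and
$z^2+\chi(b)$ has hyperbolic dimension $2$. This set is uncountable, since
$Y$ is locally compact and has no isolated point. We fix $b$ in it.

Both critical orbits are bounded, so $J(f_b)$ is connected. An indifferent
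cycle in $J(f_b)$ would lie in the closure of $P(f_b)$, and so it would
meet $K_b$. But the periodic points in $K_b$ are repelling, since this
property is preserved by topological conjugacy. By Theorem
\ref{thm:delta}, the radial points of $z^2+\chi(b)$ form a set of
dimension $2$. The conjugacy takes them to radial points of $f_b$. By (c)
and Theorem \ref{thm:delta}, $J(f_b)$ has dimension $2$ and
$\delta(f_b)=2$. This proves (1), and it shows that there is no
$t$-conformal measure for $t<2$.

A $2$-conformal measure exists and has an atom at $1$, so $1\in J(f_b)$.
By Lemma \ref{lem:uniform} and Lemma \ref{lem:atom}, $m_{1,t}$ is
$t$-conformal for every $t\ge2$. Let $m$ be any $t$-conformal measure. By
Lemma \ref{lem:atom}, its restriction to the complement of the inverse
orbit of $1$ satisfies \eqref{eq:conf}. If this restriction were not zero,
its normalization would be a $t$-conformal measure without an atom at $1$,
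contrary to Proposition \ref{prop:generic}. Hence it is zero, and
$m=m_{1,t}$.
\end{proof}

\end{document}
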